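\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\adj}{adj}
\numberwithin{equation}{section}

\begin{document}

\title[Harnack's theorem for real algebraic sets]{Harnack's theorem for real algebraic sets in three and four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest number of connected components of a real
algebraic subset of $\R^n$, $n\leq 4$, defined by polynomials of
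degree at most $d$. No assumption is made on the number of equations,
the dimension or the singularities. In three variables the maximum is
the B\'ezout number $d^3$. In four variables it is
$\frac32d^3(d-1)+1$ for every $d\geq 3$. We deduce the complete list
of pairs $(n,d)$ for which B\'ezout's bound $d^n$ holds for real
components, and the sharp bound on the number of isolated real zeros
of a quaternary sum of squares. The proofs use the duality of
isolated solutions, polar curves, and the Harnack-Thom congruence
combined with a growth estimate for local cohomology.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Teh}, Teh extended the Harnack-Thom theorem to groups of
algebraic cycles and to real quasiprojective varieties, singular ones
included. Such results compare the real points $\re X$ of a variety
$X$ with its complex points. Harnack's original theorem \cite{Har}
does more for plane curves: it gives the exact maximum of the number
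of components in terms of the degree. We study this question for
arbitrary real algebraic sets. Let $N(n,d)$ be the largest number of
connected components of a subset of $\R^n$ defined by finitely many
polynomial equations of degree at most $d$.

A grid of points gives $N(n,d)\geq d^n$. Following Petrovskii and
Oleinik \cite{PO}, Milnor \cite{Mil} and Thom \cite{Thom} bounded the
total Betti number of a real algebraic set, and in Milnor's form the
estimate gives
$$d^n\leq N(n,d)\leq d(2d-1)^{n-1}.$$
For $n=3$ and $n=4$ the upper bound has leading term $4d^3$ and
$8d^4$. Benedetti, Loeser and Risler \cite{BLR} improved it when
there are few equations. For equations of unequal degrees the product
of the degrees does not even bound the number of isolated real
solutions (see \cite{Ful}), and Barone and Basu \cite{BB} found a
substitute which is sharp up to a constant depending on $n$. Choi, Lam
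and Reznick \cite{CLR} showed that a finite set defined in degree $d$
has at most $d^n$ points when $n=2$, and raised the question for more
variables. Koll\'ar \cite{Kol} discusses the parallel question for
\L ojasiewicz exponents. The common difficulty is that one singular or
multiple complex component can carry many real components.

In section 2 we collect the classical tools. In section 3 we bound the
contribution of the curves in a complex zero set. In section 4 we do
the same for the surfaces in $\C^4$, which is the main step. In section
5 we add these contributions, and in section 6 we show by Harnack's
method of small perturbations that the resulting bounds are attained.
This gives our main theorem:
$$N(3,d)=d^3,\qquad
N(4,d)=\begin{cases} d^4, & \text{if } d\leq 2;\\[2pt]
\frac32d^3(d-1)+1, & \text{if } d\geq 3.\end{cases}$$
In section 7 we deduce that $N(n,d)=d^n$ exactly when $d=1$, $n\leq 3$
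or $(n,d)=(4,2)$, and we settle the question of Choi, Lam and Reznick
for $n=3$.

We do not determine $N(n,d)$ for $n\geq 5$. In those dimensions our
upper bound covers only systems whose complex zero set has dimension
at most one.

\section{Review of B\'ezout's theorem and Harnack's inequality}
Let $f_1,\dots,f_r$ be real polynomials in $n$ variables of degree at
most $d$, and let $X\subset\C^n$ be their zero set. An algebraic set
$Z$ is real if it is invariant under conjugation. We write $\re Z$ for
its set of real points and $b_0$ for the number of connected
components. Let $X_k$ be the union of the $k$-dimensional irreducible
components of $X$.

Fix general real linear combinations $q_1,\dots,q_n$ of the $f_i$, and
let $Y_c$ be the scheme $q_1=\cdots=q_c=0$. By Bertini's theorem,
$Y_c-X$ is empty or nonsingular of codimension $c$. So an irreducible
component $Z$ of $X$ of codimension $c$ is a component of $Y_c$. Let
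$e(Z)$ be its multiplicity in $Y_c$ and put $\mu(Z)=e(Z)\deg Z$. We
extend $\mu$ additively to unions of components of equal dimension.

\begin{definition}
Let $\Gamma\subset\C^m$ be a finite scheme of length $\delta$. Let
$h_\Gamma(j)$ be the dimension of the image in $\OO(\Gamma)$ of the
polynomials of degree at most $j$. The \emph{exponents} of $\Gamma$
are the integers $0=a_1<a_2\leq\cdots\leq a_\delta$ such that
$h_\Gamma(j)=\#\{i\mid a_i\leq j\}$. We put
$$\sigma(\Gamma)=\sum_i a_i=\sum_{j\geq0}\big(\delta-h_\Gamma(j)\big).$$
\end{definition}

The number $\delta-h_\Gamma(j)$ does not increase when $\Gamma$ is
replaced by a subscheme. Hence neither does $\sigma(\Gamma)$ nor the
largest exponent. The next two lemmas are forms of arguments of
Macaulay and of Castelnuovo.

\begin{lemma}\label{macaulay}
If all exponents of $\Gamma\subset\C^m$ are at most $t$, then
$\sigma(\Gamma)\leq\frac{m}{m+1}\,t\delta$.
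\end{lemma}

\begin{proof}
The exponents are the degrees of the standard monomials of $\Gamma$
for a monomial order refining the degree. Suppose that $n_j$ of them
have degree $j$. Every divisor of a standard monomial is standard.
Counting the pairs of standard monomials $u,\ x_iu$ with $\deg u=j$,
weighted by the power of $x_i$ in $x_iu$, gives
$(j+1)n_{j+1}\leq(j+m)n_j$. Thus $n_j/\binom{j+m-1}{m-1}$ is
nonincreasing. So the mean exponent is at most the mean degree of all
monomials of degree at most $t$, which is $mt/(m+1)$.
\end{proof}

\begin{lemma}\label{harnack}
Let $C\subset\C^n$ be a reduced real curve which is irreducible over
$\R$, and let $\Gamma$ be a general hyperplane section of $C$. Then
$b_0(\re C)\leq\sigma(\Gamma)+1$.
\end{lemma}

\begin{proof}
Let $\delta$, $p_a$ and $h_C$ be the degree, the arithmetic genus and
the Hilbert function of the projective closure of $C$. We have
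$h_C(j)-h_C(j-1)\geq h_\Gamma(j)$. Summing up to a large $j$ gives
$\delta j+1-p_a\geq\delta(j+1)-\sigma(\Gamma)$, that is,
$p_a+\delta\leq\sigma(\Gamma)+1$. It remains to show that
$b_0(\re C)\leq p_a+\delta$.

Suppose that $C$ is irreducible over $\C$, of geometric genus $g$. By
Harnack's inequality the nonsingular projective model has at most
$g+1$ real circles. After the at most $\delta$ points at infinity are
removed, at most $g+\delta$ pieces remain. A real point of $C$ which
is not in their image is singular, and there are at most $p_a-g$
singular points. If instead $C$ consists of two conjugate components,
then all its real points are singular, and there are at most $p_a+1$
singular points.
\end{proof}

\begin{definition}
Let $A\subset\R^n$ be a real algebraic set and $\ell$ a real linear
form. A \emph{peak} is a pair $(p,\epsilon)$, where $\epsilon=\pm1$
and $p$ is a strict local maximum of $\epsilon\ell$ on $A$. We call
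$p$ a \emph{peak point}. We write $A_t=A\cap\{\ell=t\}$.
\end{definition}

A point belongs to two peaks exactly when it is isolated in $A$.

\begin{lemma}\label{peaks}
For almost every $\ell$ and all large $t$, if $N$ components of $A$
contain $w$ peaks in total, then
$$2N\leq w+b_0(A_t)+b_0(A_{-t}).$$
\end{lemma}

\begin{proof}
Let $K$ be a component. The linear forms bounded above on $K$ form a
convex cone, whose boundary has measure zero. A form in the interior
attains its maximum on $K$. The maximum point is unique wherever the
convex function $\ell\mapsto\sup_K\ell$ is differentiable, hence
almost everywhere. So for almost every $\ell$ and each sign
$\epsilon$, either $K$ contains a peak of sign $\epsilon$ or $K$ meets
$A_{\epsilon t}$ for all large $t$.
\end{proof}

\begin{lemma}\label{hypersurface}
The real zero set of a nonzero polynomial $f$ of degree at most $a$ in
$n$ variables has at most $a^n$ components.
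\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Choose a sequence
of positive numbers $\eta\to0$ such that the hypersurfaces $f=\pm\eta$
are nonsingular. A general $\ell$ has finitely many critical points on
each of them, hence at most $a(a-1)^{n-1}$. Let $(p,\epsilon)$ be a
peak and $B$ a small closed ball around $p$. For small $\eta$, the
maximum of $\epsilon\ell$ on $B\cap\{|f|\leq\eta\}$ exceeds
$\epsilon\ell(p)$ and is attained in the interior of $B$, at one of
these critical points. So there are at most $2a(a-1)^{n-1}$ peaks. By
Lemma \ref{peaks} there are at most $a(a-1)^{n-1}+a^{n-1}\leq a^n$
components.
\end{proof}

\section{The Curve Theorem}
The exponents of a complete intersection of $m$ general polynomials of
degree $d$ are symmetric about $m(d-1)/2$. One half of this symmetry
survives for any collection of isolated solutions, whatever the rest
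of the zero set may be.

\begin{lemma}\label{duality}
Let $g_1,\dots,g_m$ be polynomials of degree at most $d$ on $\C^m$ and
suppose that $s=m(d-1)\geq2$. Let $\Gamma$ be a nonempty finite open
subscheme of their zero scheme, of length $\delta$. Then
\begin{enumerate}
\item all exponents of $\Gamma$ are at most $s$, and at most one of
them equals $s$;
\item $\sigma(\Gamma)\leq s\delta/2$;
\item if no exponent equals $s$, then $\sigma(\Gamma)\leq s\delta/2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g_i(x)-g_i(y)=\sum_jg_{ij}(x,y)(x_j-y_j)$ with
$\deg g_{ij}\leq d-1$. The B\'ezoutian $\Theta=\det(g_{ij})$ has total
degree at most $s$. Let $A=\OO(\Gamma)=\prod_pA_p$. By the theorem of
Scheja and Storch \cite{SS}, the image of $\Theta$ in $A_p\otimes A_p$
is a nondegenerate tensor. Its image in $A_p\otimes A_{p'}$ is zero
for $p\neq p'$, since every $x_j-y_j$ annihilates it and one of these
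is a unit. So $\Theta$ is nondegenerate in $A\otimes A$.

Take a basis of $A$ adapted to the filtration by degree. The $(i,k)$
entry of $\Theta$ vanishes when $a_i+a_k>s$. Since the determinant is
nonzero, there is a permutation $\pi$ with
$$a_i+a_{\pi(i)}\leq s\qquad\text{for all } i.$$
Only $a_1$ is zero, which gives (1), and summation gives (2). In case
(3), the inequalities for $i=1$ and $i=\pi^{-1}(1)$ are strict. If
these indices coincide, the two sides differ by $s\geq2$. Thus
$2\sigma(\Gamma)\leq s\delta-2$.
\end{proof}

\begin{theorem}[The curve theorem]\label{curve}
Suppose that $n\geq3$ and $d\geq2$. Then
$$b_0(\re X_1)\leq\tfrac12(n-1)(d-1)\,\mu(X_1)+1.$$
\end{theorem}

\begin{proof}
Put $s=(n-1)(d-1)$ and let $H$ be a general hyperplane. For a
component $C$ of $X_1$ over $\R$, let $\Gamma_C$ be the open subscheme
of $Y_{n-1}\cap H$ supported on $C\cap H$. It has length $\mu(C)$, and
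Lemma \ref{harnack} gives $b_0(\re C)\leq\sigma(\Gamma_C)+1$. By Lemma
\ref{duality} this is at most $s\mu(C)/2$ if $s$ is not an exponent of
$\Gamma_C$, and at most $s\mu(C)/2+1$ otherwise.

Suppose that $s$ were an exponent of two of the schemes $\Gamma_C$.
Their union $\Gamma$ would satisfy
$h_\Gamma(s-1)\leq\operatorname{length}\Gamma-2$, contrary to Lemma
\ref{duality}(1). So the extra $1$ occurs at most once.
\end{proof}

\begin{corollary}\label{dimone}
If $n\geq3$ and $\dim X\leq1$, then
$$b_0(\re X)\leq\max\Big\{d^n,\ \tfrac12(n-1)d^{n-1}(d-1)+1\Big\}.$$
\end{corollary}

\begin{proof}
We may assume that $d\geq2$. The components of the curve $Y_{n-1}$
which do not lie in $X$ have total degree at most $d^{n-1}-\mu(X_1)$.
They contain $X_0$, and $q_n$ vanishes identically on none of them.
Hence $d\mu(X_1)+\#X_0\leq d^n$. This suffices if $X_1$ is empty.
Otherwise put $\alpha=\frac12(n-1)(d-1)$, so that
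$$b_0(\re X)\leq\alpha\mu(X_1)+\#X_0+1.$$
The right side is at most $\alpha d^{n-1}+1$ if $\alpha\geq d$, and it
is strictly less than $d^n+1$ if $\alpha<d$.
\end{proof}

\section{The Surface Theorem}
Throughout this section $n=4$, $\dim X\leq2$, and the largest degree
of the $f_i$ is exactly $d\geq2$. Then $q_1$ and $q_2$ are coprime of
degree $d$. Their homogenizations $Q_1,Q_2$ define a complete
intersection surface in $\PP^4$ with affine part $Y=Y_2$. As a set,
$$Y=Z'\cup Z''\cup R.$$
Here $Z'$ is the union of the components of $X_2$ with $e=1$, $Z''$ is
the union of those with $e\geq2$, and $R$ is the union of the
components of $Y$ not contained in $X$. All three are real. Since $Y$
is Cohen-Macaulay, it is reduced outside $Z''$. We write $\Sing Y$ for
the singular locus of the scheme $Y$, and we put
$$\alpha=\tfrac32(d-1),\qquad \beta=\tfrac32(d-1)^2+d.$$

We use general real coordinates $x_1,\dots,x_4$ and take peaks with
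respect to $\ell=x_1$. On a nonsingular complete intersection of type
$(d,d)$, the function $x_1$ has at most $3(d-1)^2$ critical points per
unit of degree (see \cite{Kol}). We need a bound of this strength for
a part of $Y$ with arbitrary singularities, and each isolated real
point must be counted twice.

\begin{lemma}\label{slice}
Let $Z$ be $Z'$ or $Z''$. For general $t\in\R$,
$$b_0\big((\re Z)_t\big)\leq\min\Big\{d\mu(Z),\ \tfrac{4d-1}{3}\deg Z\Big\}.$$
\end{lemma}

\begin{proof}
The slice $Z\cap\{x_1=t\}$ is a union of components of the curve
$q_1=q_2=0$ in $\C^3$. Its degree is $\deg Z$, or $\mu(Z)$ when
multiplicities are counted. Let $C$ be one of its components over
$\R$, of multiplicity $e$, and let $\Gamma$ be a general plane section
of $C$. By Lemma \ref{duality}, $\sigma(\Gamma)\leq(d-1)e\deg C$ and
the exponents of $\Gamma$ are at most $2(d-1)$. By Lemma
\ref{macaulay} we also have $\sigma(\Gamma)\leq\frac43(d-1)\deg C$.
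Now apply Lemma \ref{harnack}, use $1\leq\deg C$, and sum over $C$.
\end{proof}

\begin{lemma}\label{singular}
Let $D\subset\Sing Y$ be a reduced real curve with no component
contained in $Z''$. Then $b_0(\re D)\leq\alpha\deg D$.
\end{lemma}

\begin{proof}
We may assume that $D$ is irreducible over $\R$ and is not a line. Let
$H\cong\PP^3$ be a general hyperplane, let $G\subset H$ be the curve
$Q_1=Q_2=0$, and put $\Gamma=D\cap H$. Then
$\omega_G=\OO_G(2d-4)$, and $G$ is reduced and singular at the points
of $\Gamma$. Let $\nu:G'\to G$ be the map which normalizes $G$ at
these points and is an isomorphism elsewhere. Its conductor
$\mathfrak c$ is an ideal with zero set $\Gamma$, and
$\nu_*\omega_{G'}=\mathfrak c(2d-4)$. By duality,
$$H^1(G,\mathfrak c(2d-3))\cong H^0(G',\nu^*\OO(-1))^*.$$

A section of $\nu^*\OO(-1)$ vanishes on $G'_{\rm red}$, so it vanishes
near $\nu^{-1}(\Gamma)$. It is therefore a section of $\OO_G(-1)$.
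Every section of $\OO_G(j)$ is the restriction of a form of degree
$j$, because $G$ is a complete intersection. It follows that the group
above is zero, and then that forms of degree $2d-3$ surject onto
$\OO(\Gamma)$. Lemmas \ref{macaulay} and \ref{harnack} give
$$b_0(\re D)\leq\tfrac34(2d-3)\deg D+1
=\alpha\deg D-\tfrac34\deg D+1\leq\alpha\deg D.\qedhere$$
\end{proof}

Let $U=Z'-(Z''\cup R)$, which is open in $Y$, and let
$$J=\partial_3q_1\,\partial_4q_2-\partial_4q_1\,\partial_3q_2.$$
This polynomial vanishes on $\Sing Y$ but on no component of $Z'$.
Consider the components of its divisor on $Z'$ which meet $U$. Let
$\Pi$ be the union of those not contained in $\Sing Y$. Among the
others, let $D_2$ be the union of those of multiplicity at most $2$,
and let $D_3$ be the union of the rest. These three curves are real.

Let $\nabla q_i$ and $B_i$ be the gradient and the Hessian matrix of
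$q_i$ in the three variables $x_2,x_3,x_4$. Write
$$\adj(\lambda_1B_1+\lambda_2B_2)
=\lambda_1^2A_{11}+\lambda_1\lambda_2A_{12}+\lambda_2^2A_{22}$$
and define
$$\Delta=\nabla q_2^{\,T}A_{11}\nabla q_2
-\nabla q_1^{\,T}A_{12}\nabla q_2+\nabla q_1^{\,T}A_{22}\nabla q_1.$$
The polynomial $\Delta$ is symmetric in $q_1,q_2$ and has degree at
most $4d-6$.

Suppose that $\nabla q_1(p)\neq0$ at a point $p\in\Sing Y$. Near $p$
the hypersurface $q_1=0$ has coordinates $u,v,x_1$, where $u,v$ are
two of $x_2,x_3,x_4$. Let $g(u,v,x_1)$ be the restriction of $q_2$ to
it. Along $\Sing Y$ we have $\nabla q_2=-\lambda\nabla q_1$ for a
function $\lambda$, and
\begin{equation}\label{hessian}
\Delta=\nabla q_1^{\,T}\adj(\lambda B_1+B_2)\nabla q_1
=(\text{unit})\cdot(g_{uu}g_{vv}-g_{uv}^2).
\end{equation}

\begin{lemma}\label{nodal}
\begin{enumerate}
\item Every component of $D_2$ has multiplicity exactly $2$ in the
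divisor of $J$, and $\Delta$ does not vanish identically on it.
\item Let $p\in D_2\cap U$. If $\Delta$ has order at most $1$ on some
branch of $D_2$ at $p$, then near $p$ the set $\Sing Y$ is a
nonsingular curve with local coordinate $x_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The multiplicity is the colength of $(q_1,q_2,J)$ at a general
point $p$ of the component, inside the slice $x_1=x_1(p)$. If both
gradients vanished at $p$, all three functions would lie in
$\mathfrak m_p^2$ and the colength would be at least $4$. So we may
assume that $\nabla q_1(p)\neq0$. The colength is then that of
$(g,\theta g)$ in the variables $u,v$. Here $g$ vanishes to order at
least $2$ at $p$, and
$\theta=\partial_3q_1\,\partial_4-\partial_4q_1\,\partial_3$ is a
vector field on the $(u,v)$-plane. Thus the colength is at least $2$.

If $\theta g\in\mathfrak m_p^2$, the colength is at least $4$.
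Otherwise, if the quadratic part of $g$ is the square of a linear
form, the curve $\theta g=0$ is tangent to the kernel of this form.
Then $g$ has order at least $3$ on that curve. So colength $2$ forces
the quadratic part to be nondegenerate, and $\Delta(p)\neq0$ by
(\ref{hessian}).

(2) Since $\Delta$ is quadratic in the gradients, we may again assume
that $\nabla q_1(p)\neq0$. By (\ref{hessian}), the Hessian matrix of
$g$ in $u,v$ is nonzero at $p$. The Morse lemma with parameters gives
a change of coordinates, fixing $x_1$, after which
$g=v^2+k(u,x_1)$. The branch is given by $v=h(u,x_1)=0$ with $h$
irreducible. As $k$ is singular along it, $k=h^2k_1$. On the branch,
$$\Delta=(\text{unit})\cdot h_u^2\,k_1.$$
Hence $h_u(p)\neq0$, and $k_1$ is a unit or defines a nonsingular
curve transverse to $h=0$. The singular set of $v^2+h^2k_1=0$ near $p$
is therefore the curve $v=h=0$, on which $x_1$ is a coordinate.
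\end{proof}

\begin{proposition}\label{simple}
At most $\beta\mu(Z')$ components of $\re Z'$ are contained in $U$.
\end{proposition}

\begin{proof}
Put $\mu=\mu(Z')=\deg Z'$. By Lemma \ref{nodal}(1) and B\'ezout's
theorem,
\begin{equation}\label{polar}
\deg\Pi+2\deg D_2+3\deg D_3\leq2(d-1)\mu.
\end{equation}
As the coordinates are general, dimension counts show the following.
\begin{enumerate}
\item[(a)] The function $x_1$ has finitely many critical points on
$U-\Sing Y$.
\item[(b)] No tangent plane of $U-\Sing Y$ is the kernel of
$(dx_1,dx_2)$. So the matrix $(\partial_jq_i)_{j=3,4}$ is nowhere zero
on this set.
\item[(c)] For $p\in U\cap\Sing Y$, the span of $dq_1(p),dq_2(p)$
meets the span of $dx_1,dx_2$ only in $0$.
\end{enumerate}
For (c), note that the former spans have dimension at most one. They
sweep out at most a curve in $\PP^3$, and a general line misses it.

Let $\widetilde\Pi$ be the normalization of the projective closure of
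$\Pi$. By (b) there is a unique morphism
$\lambda=(\lambda_1:\lambda_2):\widetilde\Pi\to\PP^1$ such that
$$\lambda_1dq_1+\lambda_2dq_2=a\,dx_1+b\,dx_2.$$
The points of a general fibre of $\lambda$ are isolated common zeros
on $Z'$ of the two polynomials
$\lambda_1\partial_jq_1+\lambda_2\partial_jq_2$, $j=3,4$. Hence
$\deg\lambda^*\OO(1)\leq(d-1)^2\mu$. The coefficient $b$ is a section
of $\lambda^*\OO(1)\otimes\OO(d-1)$, and by (a) it vanishes
identically on no component.

Call a branch of $\Pi$ \emph{marked} if $b$ vanishes at its centre,
and call a branch of $D_2$ \emph{marked} if $\Delta$ has order at
least $2$ on it. The number of marked branches is at most
$$w=(d-1)^2\mu+(d-1)\deg\Pi+(2d-3)\deg D_2.$$

Let $p\in U-D_3$ be a peak point of $\re Z'$. Then $J(p)=0$, for
otherwise $x_1,x_2$ would be local coordinates on $\re Z'$. So
$p\in\Pi\cup D_2$. We claim that every branch of $\Pi\cup D_2$ at $p$
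is marked. For $D_2$ this follows from Lemma \ref{nodal}(2), because a
nonsingular real curve with coordinate $x_1$ cannot pass through a
peak point. For $\Pi$ it follows from (c) if $p\in\Sing Y$. If
$p\notin\Sing Y$, then $dx_1$ is a combination of $dq_1(p)$ and
$dq_2(p)$. By (b) its coefficients are proportional to $\lambda$, and
again $b=0$.

If $p$ belongs to two peaks, it is an isolated real point. Then no
branch at $p$ is invariant under conjugation, so there are at least
two branches. Consequently $U-D_3$ contains at most $w$ peaks.

We count the components which meet $D_3$ by Lemma \ref{singular}, and
the others by Lemmas \ref{peaks} and \ref{slice}. The total is at most
$$\alpha\deg D_3+\frac w2+d\mu\leq
\frac{d-1}{2}\big(\deg\Pi+2\deg D_2+3\deg D_3\big)
+\frac{(d-1)^2}{2}\mu+d\mu.$$
By (\ref{polar}) this is at most $\beta\mu$.
\end{proof}

On $Z''$ the polynomial $J$ vanishes identically, and we need another
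method. Let $S=\C[x_1,\dots,x_4]$ and let $M^i=H^i_{Z''}(S)$ be the
local cohomology modules. They are holonomic modules over the Weyl
algebra. We use the following known facts.
\begin{itemize}
\item The solution complex of $R\Gamma_{Z''}(\OO)$ is the constant
sheaf on $Z''$ (see \cite{Meb}). So the microsupport of this sheaf
lies in the union of the characteristic varieties of the $M^i$. If
$(p,dx_1)$ is outside the microsupport, then the Milnor fibre of $x_1$
on $Z''$ at $p$ is acyclic (see \cite{KS}, sections 8.6 and 11.3).
\item Since $Z''$ has pure dimension $2$, we have $M^i=0$ for
$i\neq2,3$ (see \cite{H2}). The module $M^3$ vanishes at every point
$p$ where the punctured analytic germ $Z''-\{p\}$ is connected (see
\cite{Ogus}).
\end{itemize}
Let $\rho$ be the number of points of the characteristic variety of
$M^2$ with a given general covector.

\begin{lemma}\label{parity}
The set $\re Z''$ has at most $\rho+\frac12(\deg Z'')^2$ peak points.
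\end{lemma}

\begin{proof}
Let $(p,\epsilon)$ be a peak and $B$ a small closed ball around $p$ in
$\C^4$. For small $\eta>0$ the Milnor fibre
$Z''\cap B\cap\{x_1=x_1(p)+\epsilon\eta\}$ is invariant under
conjugation and has no real point. Its Euler characteristic is
therefore even, which is the Harnack-Thom congruence. So the fibre is
not acyclic. Thus $(p,dx_1)$ lies in the characteristic variety of
$M^2$, or $p$ lies in the support of $M^3$.

In the second case two local analytic components of $Z''$ meet only at
$p$. Let $\nu:\widetilde Z\to Z''$ be the normalization and consider
$$\widetilde Z\times\widetilde Z\longrightarrow\C^4,\qquad
(y,z)\longmapsto\nu(y)-\nu(z).$$
Each such $p$ gives two isolated points of the fibre over $0$. The map
is open at these points, and by B\'ezout's theorem its general fibre
has at most $(\deg Z'')^2$ points.
\end{proof}

\begin{lemma}\label{growth}
$\rho\leq\frac{2}{15}(7d^2-9d+3)\,\mu(Z'')$.
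\end{lemma}

\begin{proof}
Put $\mu=\mu(Z'')$. For a good filtration, $\operatorname{gr}M^2$ has
rank at least $\rho$ over the ring of symbols
$\C[\xi_1,\dots,\xi_4]$. Lifting homogeneous elements, we obtain
$u_1,\dots,u_\rho\in M^2$ which are linearly independent over
$\C[\partial_1,\dots,\partial_4]$. For even $j$ let $W_j$ be the span
of the $\partial^\gamma u_i$ with $j/2\leq|\gamma|\leq j$. Then
\begin{equation}\label{lower}
\dim W_j=\frac{15}{16}\,\rho\,\frac{j^4}{24}+O(j^3).
\end{equation}

Let $T=\C[x_0,\dots,x_4]$, let $\mathfrak a\subset T$ be the ideal of
the projective closure of $Z''$, and consider the graded module
$$L=H^2_{(Q_1,Q_2)}(T)=T_{Q_1Q_2}/(T_{Q_1}+T_{Q_2}).$$
The elements of $L$ killed by a power of $\mathfrak a$ form the module
$H^2_{\mathfrak a}(T)$, whose dehomogenization is $M^2$. So the $u_i$
lift to homogeneous elements $\tilde u_i\in L$ of a common degree
$t_0$, killed by some $\mathfrak a^c$. For $j/2\leq|\gamma|\leq j$ the
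element $x_0^{|\gamma|-j/2}\partial^\gamma\tilde u_i$ lies in
$$V_j=\{u\in L_{t_0-j/2}\mid\mathfrak a^{j+c}u=0\}.$$
Hence $\dim W_j\leq\dim V_j$.

Filter $V_j$ by the subspaces
$$F_{a,b}=\{u\in V_j\mid Q_1^au=0,\ Q_1^{a-1}Q_2^bu=0\},
\qquad a\geq1,\ b\geq0,$$
in lexicographic order. The submodule of $L$ killed by $Q_1$ and $Q_2$
is $\big(T/(Q_1,Q_2)\big)\cdot(Q_1Q_2)^{-1}$. Let $K$ be the submodule
of $T/(Q_1,Q_2)$ consisting of the elements killed by a power of
$\mathfrak a$. Multiplication by $Q_1^{a-1}Q_2^{b-1}$ embeds
$F_{a,b}/F_{a,b-1}$ in the part of $K$ of degree $(a+b)d+t_0-j/2$. The
module $K$ is zero in negative degrees, and
$\dim K_t=\frac12\mu t^2+O(t+1)$ for $t\geq0$.

We claim that $F_{a,b}=F_{a,b-1}$ when $(a-1)+2(b-1)\geq j+c$. The
ring $T/(Q_1,Q_2)$ has no embedded primes, so it suffices to show that
$Q_1^{a-1}Q_2^{b-1}u$ vanishes at each minimal prime $\mathfrak p$ of
$\mathfrak a$, for $u\in F_{a,b}$. Let $\mathfrak m$ be the maximal
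ideal of $T_{\mathfrak p}$. Since $e\geq2$, the classes of $Q_1,Q_2$
in $\mathfrak m/\mathfrak m^2$ are dependent. If the class of $Q_1$ is
zero, so is that of $Q_2$, because $q_1$ is general. In either case
$Q_2\equiv y$ modulo $Q_1$ for some $y\in\mathfrak m^2$. As
$Q_1^au=0$, we get
$$Q_1^{a-1}Q_2^{b-1}u=Q_1^{a-1}y^{b-1}u\in\mathfrak m^{j+c}u=0.$$

So only pairs with $a+2b\leq j+O(1)$ contribute. For these,
$$(a+b)d+t_0-\frac j2\leq\kappa_1a+\kappa_2(2b)+O(1),\qquad
\kappa_1=d-\frac12,\quad\kappa_2=\frac{d-1}{2}.$$
Comparing the sum over $(a,b)$ with an integral gives
\begin{align*}
\dim V_j&\leq\frac\mu4
\iint_{\substack{y_1,y_2\geq0\\ y_1+y_2\leq j}}
(\kappa_1y_1+\kappa_2y_2)^2\,dy_1\,dy_2+O(j^3)\\
&=\frac\mu2(\kappa_1^2+\kappa_1\kappa_2+\kappa_2^2)\frac{j^4}{24}+O(j^3).
\end{align*}
Since $\kappa_1^2+\kappa_1\kappa_2+\kappa_2^2=\frac14(7d^2-9d+3)$, the
lemma follows from (\ref{lower}).
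\end{proof}

\begin{proposition}\label{multiple}
$b_0(\re Z'')\leq\beta\mu(Z'')$.
\end{proposition}

\begin{proof}
Put $\mu=\mu(Z'')$, so that $\deg Z''\leq\mu/2\leq d^2/2$. Each peak
point belongs to at most two peaks. Lemmas \ref{peaks}, \ref{slice},
\ref{parity} and \ref{growth} give
$$b_0(\re Z'')\leq
\left(\frac{2(7d^2-9d+3)}{15}+\frac{d^2}{8}+\frac{4d-1}{6}\right)\mu
=\left(\beta-\frac{53d^2-176d+152}{120}\right)\mu.$$
The last quadratic polynomial has negative discriminant, so it is
positive.
\end{proof}

\begin{theorem}[The surface theorem]\label{surface}
Let $E$ be the union of the irreducible curves in $Z'\cap R$ which are
not contained in $Z''$. Then
$$b_0(\re X_2)\leq\beta\mu(X_2)+\alpha\deg E.$$
\end{theorem}

\begin{proof}
By Proposition \ref{multiple}, at most $\beta\mu(Z'')$ components meet
$Z''$. The others are components of $\re Z'$, and by Proposition
\ref{simple} at most $\beta\mu(Z')$ of them miss $R$. Each remaining
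component contains a point $p\in(Z'\cap R)-Z''$. The local ring of $Y$
at $p$ is Cohen-Macaulay of dimension $2$, so its punctured spectrum
is connected by Hartshorne's theorem \cite{H1}. Hence $p$ is not
isolated in $Z'\cap R$, and $p\in E$. Since $E\subset\Sing Y$, Lemma
\ref{singular} bounds the number of these components by
$\alpha\deg E$.
\end{proof}

\section{The Generalized Harnack Inequality}
Let $m(d)=d^4$ for $0\leq d\leq2$, and let
$m(d)=\frac32d^3(d-1)+1$ for $d\geq3$.

\begin{theorem}\label{upper}
For every $d\geq1$ we have $N(3,d)\leq d^3$ and $N(4,d)\leq m(d)$.
\end{theorem}

\begin{proof}
Both bounds increase with $d$ and are clear for $d=1$. So we may
assume that the largest degree of the $f_i$ is exactly $d\geq2$.

Suppose first that the $f_i$ have no common factor, so that
$\dim X\leq n-2$. For $n=3$ the result is Corollary \ref{dimone},
because $d^2(d-1)+1\leq d^3$. For $n=4$ we use the notation of
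section 4. We have $\deg R\leq d^2-\mu(X_2)$, and $q_3$ vanishes
identically on no component of $R$. The divisor of $q_3$ on $R$
contains $E$. It contains each component $C$ of $X_1$ with
multiplicity $e(C)$, because the schemes $Y$ and $R$ agree at the
generic point of $C$. Its components not contained in $X$ pass through
all points of $X_0$ and meet $q_4=0$ in a finite set. B\'ezout's
theorem now gives
\begin{equation}\label{budget}
d^2\mu(X_2)+d\big(\mu(X_1)+\deg E\big)+\#X_0\leq d^4.
\end{equation}
Theorems \ref{curve} and \ref{surface} give
\begin{equation}\label{sum}
b_0(\re X)\leq\beta\mu(X_2)+\alpha\big(\mu(X_1)+\deg E\big)+\#X_0+1,
\end{equation}
where the last term may be omitted if $X_1$ is empty.

If $d\geq3$, then $d\leq\alpha$ and $\beta\leq\alpha d$. So the right
side of (\ref{sum}) is at most $\frac\alpha d\,d^4+1=m(d)$. If $d=2$,
then $\beta=\frac72<d^2$ and $\alpha=\frac32<d$. By (\ref{budget}) we
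get $b_0(\re X)\leq16$ when $X_1$ is empty and $b_0(\re X)<17$
otherwise.

In general, let $f$ be the greatest common divisor of the $f_i$, of
degree $a$. Then $X$ is the union of $\{f=0\}$ and the zero set of the
$f_i/f$. By Lemma \ref{hypersurface} and the case already treated,
$b_0(\re X)$ is at most $a^3+(d-a)^3\leq d^3$ for $n=3$. For $n=4$ it
is at most $a^4+m(d-a)$. This does not exceed $m(d)$, since $m(d)-d^4$
is nondecreasing.
\end{proof}

\section{A construction of Harnack}
A nonsingular real projective curve of genus $g$ is an M-curve if it
has $g+1$ real components. Bertrand \cite{Ber}, building on the work
of Itenberg and Viro \cite{IV}, constructed asymptotically maximal
complete intersections, and Pasquereau \cite{Pas} obtained M-curves of
type $(d,d)$ in $\PP^3$ by patchworking. We need M-curves in $\PP^4$
in a special position with respect to a hyperplane. We obtain them by
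running Harnack's induction \cite{Har} on a cone.

\begin{definition}
An M-curve $W\subset\PP^N$ \emph{has $k$ bases} if one component of
$\re W$ contains $k$ disjoint closed arcs with the following property.
For each arc there is a real hyperplane which meets $W$ transversally,
and only in interior points of that arc.
\end{definition}

\begin{proposition}\label{tower}
Let $W\subset\PP^N$ be a complete intersection M-curve with $k$ bases,
$2\leq k\leq4$. Let $\widehat W\subset\PP^{N+1}$ be the cone over $W$,
with new coordinate $z$. For every $d\geq1$ there is a real form $F_d$
of degree $d$, monic in $z$, such that
$W_d=\widehat W\cap\{F_d=0\}$ is an M-curve with $k-1$ bases.
Moreover $W_2$ has two bases.
\end{proposition}

\begin{proof}
Orient the component $O$ of $\re W$ which carries the arcs, and name
them $I_0,J_1,I_1,J_2$ in cyclic order. If $k<4$, omit $J_2$, or both
$J_1$ and $J_2$, together with all conditions on them. The index of
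$I_j$ is read modulo $2$. Let $L_i$ be the hyperplane belonging to
$J_i$, extended to a hyperplane through the vertex of $\widehat W$.
Let $G_j$ be a product of $j$ general real linear forms close to the
one belonging to $I_j$. Its zeros on $W$ are simple and lie in the
interior of $I_j$.

We construct $F_j$ inductively so that $F_j|_{z=0}$ is a nonzero
constant multiple of $G_j$ and $W_j$ is an M-curve. We also require an
oriented component $O_j$ of $\re W_j$ with disjoint arcs
$A_j,B_1,B_2$ such that:
\begin{enumerate}
\item $A_j$ contains $W_j\cap\{z=0\}$ and projects bijectively onto
$I_j$, preserving orientation, and $\partial F_j/\partial z\neq0$ on
$A_j$;
\item $L_i$ meets $W_j$ transversally, in interior points of $B_i$;
\item $(A_j,B_1,B_2)$ has the same cyclic order as $(I_j,J_1,J_2)$.
\end{enumerate}
Start with $F_1=z+G_1$, and put $F_{j+1}=zF_j+\eta G_{j+1}$ with
$\eta\neq0$ small. Identify $W$ with $\widehat W\cap\{z=0\}$. The
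curve $W\cup W_j$ has $s=j\deg W$ nodes $p_1,\dots,p_s$, which occur
in the same order on $I_j$ and on $A_j$. Since $G_{j+1}$ does not
vanish at them, $W_{j+1}$ is nonsingular, of genus
$g(W)+g(W_j)+s-1$.

In an affine chart over $I_j$, the arc $A_j$ is a graph $z=\phi(t)$.
Near it $F_j=v\cdot(z-\phi)$, where $v$ has constant sign. The form
$G_{j+1}$ has constant sign on $I_j$. So we can choose the sign of
$\eta$ such that $z(z-\phi)<0$ on $\re W_{j+1}$ near every node. At
each node the smoothing then joins the two left half-branches and
joins the two right half-branches. The arcs between consecutive nodes
close up into $s-1$ circles, and the rest of $O\cup O_j$ becomes one
circle $O_{j+1}$. The other $g(W)+g(W_j)$ circles persist. Hence
$W_{j+1}$ is an M-curve.

After interchanging the indices $1$ and $2$ if necessary, the cyclic
order on $O$ is $I_j,J_1,I_{j+1},J_2$. The circle $O_{j+1}$ follows
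$O$ from $p_s$ to $p_1$ and returns backwards along $O_j$. By (3) it
passes successively near
$$J_1,\quad I_{j+1},\quad J_2,\quad B_2,\quad B_1.$$
Let $A_{j+1}$ be the part which is a graph over $I_{j+1}$ near $z=0$.
Let the new $B_1$ be the part from $B_1$ through $J_1$, and the new
$B_2$ the part from $J_2$ through $B_2$. Then (1), (2) and (3) hold
again. The hyperplanes $z=0$ and $L_i$ provide the $k-1$ bases.

Finally, $F_2=z(z+G_1)+\eta G_2$. The hyperplane $z+G_1=0$ meets $W_2$
transversally at the zeros of $G_2$ on $W_1$. These points lie on the
arc of $O_2$ which is close to the part of $W_1$ over $I_0$. This arc
is disjoint from $A_2$ and gives a second base.
\end{proof}

\begin{corollary}\label{existence}
Suppose that $n=4$ and $d\geq1$, or that $d=2$ and $n\geq2$. There is
a nonsingular curve in $\C^n$, defined by $n-1$ real polynomials of
degree at most $d$, with $\frac12(n-1)d^{n-1}(d-1)+1$ real components.
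\end{corollary}

\begin{proof}
The line $\PP^1$ has four bases. Applying Proposition \ref{tower}
$n-1$ times, we obtain a complete intersection M-curve of type
$(d,\dots,d)$ in $\PP^n$ with at least one base. Its genus is
$g=1+\frac12d^{n-1}\big((n-1)d-n-1\big)$. Send the hyperplane of the
base to infinity. It cuts one real circle into $d^{n-1}$ arcs and
misses the other $g$ circles.
\end{proof}

Together with Theorem \ref{upper} and the grid of $d^n$ points, this
proves the main result.

\begin{theorem}[Harnack's theorem in three and four variables]\label{main}
For every $d\geq1$,
$$N(3,d)=d^3,\qquad
N(4,d)=\max\Big\{d^4,\ \tfrac32d^3(d-1)+1\Big\}.$$
\end{theorem}

\section{Examples}
For cubics in four variables the maximum is $82$, one more than the
B\'ezout number. For quartics it is $289$, compared with $256$. We can
now say exactly when the B\'ezout number is the right bound.

\begin{corollary}
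$N(n,d)=d^n$ if and only if $d=1$, $n\leq3$ or $(n,d)=(4,2)$.
\end{corollary}

\begin{proof}
The case $d=1$ is clear. Taking the product with $d$ points of $\R$
shows that $N(n,d)/d^n$ is nondecreasing in $n$. By Theorem \ref{main}
this ratio is $1$ for $n\leq3$ and for $(n,d)=(4,2)$, and it exceeds
$1$ for $n\geq4$, $d\geq3$. Corollary \ref{existence} gives
$N(5,2)\geq33>2^5$.
\end{proof}

\begin{corollary}\label{squares}
A sum of squares of real quaternary forms of degree $d$ has at most
$d^3$ isolated zeros in $\RP^3$, and this bound is attained.
\end{corollary}

\begin{proof}
Choose an affine chart containing all isolated zeros and apply Theorem
\ref{main}. The form
$\sum_{i=1}^3\prod_{j=1}^d(x_i-jx_0)^2$ attains the bound.
\end{proof}

The next example shows that B\'ezout's bound fails in four variables
even for isolated solutions. It also shows that the leading term in
Corollary \ref{dimone} is sharp for every $n$.

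\begin{example}
We start from a rational Harnack curve (see \cite{KO}). Consider
$w\mapsto(w^d:(1-w)^d:1)$. There are $\binom{d-1}{2}$ points $w$ in
the upper half plane with
$$\arg w=\frac{\pi a}{d},\qquad\arg(1-w)=-\frac{\pi b}{d},\qquad
a,b\geq1,\quad a+b<d.$$
They are transversal solutions of
$\operatorname{Im}w^d=\operatorname{Im}(1-w)^d=0$. Their images are
distinct and miss the image of $\RP^1$, because $|w|$ and $|1-w|$
determine $w$ up to conjugation. This persists when $w^d$ is replaced
by a nearby polynomial with $d$ distinct real roots.

Send the line where the first coordinate vanishes to infinity. We get
an affine curve $f(t,y)=0$ of degree $d$ with $\binom{d-1}{2}$
isolated real points and $d$ distinct real points at infinity. In
suitable coordinates the isolated points have $|t|<1$, and
$f(t,\cdot)$ has $d$ distinct real roots for $|t|\geq1$. The system
$$f(t-2i,y_i)=0,\qquad i=1,\dots,n-1,$$
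then has at least $(n-1)\binom{d-1}{2}d^{n-2}$ isolated solutions in
$\R^n$. For $n=4$ this exceeds $d^4$ when $d\geq9$. By Theorem
\ref{main}, the largest number of isolated real solutions of a system
of degree $d$ in four variables is $\frac32d^4+O(d^3)$.
\end{example}

\begin{example}
Finiteness of the real zero set does not restore B\'ezout's bound in
all dimensions. Let $d=2k$ and put
$$s_1=t-\tfrac53,\qquad s_i=(t-i)^2-\tfrac49\quad(i=2,3,4),\qquad
s_5=\tfrac{13}{3}-t.$$
At every real $t$ some $s_i$ is negative, and near $t=i$ all the
others are positive. Let $p$ have degree $k$ and $k$ distinct real
roots. Let $u_i$ have degree $k-1$ and $k-1$ distinct real roots near
$i$. For small $\eta>0$ consider
$$p(y_i)^2=\eta\,s_i(t)u_i(t)^2,\qquad i=1,\dots,5.$$
At a real solution, $t$ must be a root of some $u_i$. There are then
$k$ choices for $y_i$ and $2k$ for each of the other four coordinates.
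So the system has exactly $5k(k-1)d^4$ solutions in $\R^6$, which is
more than $d^6$ for $k\geq6$. The question of Choi, Lam and Reznick
therefore has a positive answer for $n\leq3$ and a negative answer for
$n\geq6$. Our results leave it open for finite sets in $\R^4$ and
$\R^5$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BB} S. Barone and S. Basu, \emph{On a real analogue of Bezout
inequality and the number of connected components of sign conditions},
Proc. London Math. Soc. \textbf{112} (2016), 115--145.

\bibitem{BLR} R. Benedetti, F. Loeser and J.-J. Risler, \emph{Bounding
the number of connected components of a real algebraic set}, Discrete
Comput. Geom. \textbf{6} (1991), 191--209.

\bibitem{Ber} B. Bertrand, \emph{Asymptotically maximal families of
hypersurfaces in toric varieties}, Geom. Dedicata \textbf{118} (2006),
49--70.

\bibitem{CLR} M.-D. Choi, T.-Y. Lam and B. Reznick, \emph{Real zeros of
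positive semidefinite forms I}, Math. Z. \textbf{171} (1980), 1--26.

\bibitem{Ful} W. Fulton, \emph{Intersection theory}, Springer, 1984.

\bibitem{Har} A. Harnack, \emph{\"Uber die Vieltheiligkeit der ebenen
algebraischen Curven}, Math. Ann. \textbf{10} (1876), 189--198.

\bibitem{H1} R. Hartshorne, \emph{Complete intersections and
connectedness}, Amer. J. Math. \textbf{84} (1962), 497--508.

\bibitem{H2} R. Hartshorne, \emph{Cohomological dimension of algebraic
varieties}, Ann. of Math. \textbf{88} (1968), 403--450.

\bibitem{IV} I. Itenberg and O. Viro, \emph{Asymptotically maximal real
algebraic hypersurfaces of projective space}, Proceedings of the 13th
G\"okova Geometry-Topology Conference, 2007, 91--105.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem{KO} R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack
curves}, Duke Math. J. \textbf{131} (2006), 499--524.

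\bibitem{Kol} J. Koll\'ar, \emph{An effective \L ojasiewicz inequality
for real polynomials}, Period. Math. Hungar. \textbf{38} (1999),
213--221.

\bibitem{Meb} Z. Mebkhout, \emph{Local cohomology of analytic spaces},
Publ. Res. Inst. Math. Sci. \textbf{12} (1977), suppl., 247--256.

\bibitem{Mil} J. Milnor, \emph{On the Betti numbers of real varieties},
Proc. Amer. Math. Soc. \textbf{15} (1964), 275--280.

\bibitem{Ogus} A. Ogus, \emph{Local cohomological dimension of
algebraic varieties}, Ann. of Math. \textbf{98} (1973), 327--365.

\bibitem{Pas} E. Pasquereau, \emph{On the topology of T-manifolds of
higher codimension}, arXiv:2602.14988.

\bibitem{PO} I. G. Petrovskii and O. A. Oleinik, \emph{On the topology
of real algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat.
\textbf{13} (1949), 389--402.

\bibitem{SS} G. Scheja and U. Storch, \emph{\"Uber Spurfunktionen bei
vollst\"andigen Durchschnitten}, J. Reine Angew. Math.
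\textbf{278/279} (1975), 174--190.

\bibitem{Teh} J.-H. Teh, \emph{Harnack-Thom theorem for higher cycle
groups and Picard varieties}, Trans. Amer. Math. Soc. \textbf{360}
(2008), 3263--3285.

\bibitem{Thom} R. Thom, \emph{Sur l'homologie des vari\'et\'es
alg\'ebriques r\'eelles}, Differential and Combinatorial Topology,
Princeton Univ. Press, 1965, 255--265.

\end{thebibliography}

\end{document}
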